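\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\dfn{\bf}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}

\title{Pontryagin classes of homotopy projective spaces with $T^4$ symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Petrie conjectured that a homotopy $\CP^n$ with a nontrivial smooth circle
action has the Pontryagin classes of $\CP^n$. We prove this, for every $n$,
when a torus of rank four acts effectively. The strongest earlier result known
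to us [Dessai-Wilking] requires a torus of rank about $n/4$. We do not settle
the conjecture for tori of rank at most three.

In a way that resembles the inertial point of view of [Goldin-Holm-Knutson], we compare the
fixed set of each element of the torus with its counterpart in a linear action,
and record the comparison at the torus-fixed points. A two-colored
Sylvester-Gallai theorem then shows that the tangent representations differ
from the linear ones by a single virtual representation, the same at every
fixed point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

In \cite{P1}, Petrie asked how much the existence of a circle action restricts
a smooth manifold of a given homotopy type. His test case was complex
projective space. Call a closed smooth manifold $M$ a {\dfn cohomology $\CP^n$}
if $H^*(M;\Z)\cong\Z[x]/\langle x^{n+1}\rangle$ with $\deg x=2$, and call its
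total Pontryagin class {\dfn standard} if
$$p(M)=(1+x^2)^{n+1}.$$
For each $n\geq3$ there are infinitely many manifolds homotopy equivalent to
$\CP^n$, with distinct Pontryagin classes (see e.g.\ \cite{Hs}).
{\dfn Petrie's conjecture} says that if such a manifold admits a nontrivial
smooth circle action, then its Pontryagin class is standard.

The conjecture is known for $n\leq4$ \cite{Dej,J}, for actions with at most
four fixed components (see \cite{Wa,Ma}), and under additional hypotheses on an
invariant stably almost complex structure \cite{Ha}. Another line of work
replaces the circle by a larger torus. Petrie himself treated effective actions
of a torus of rank $n$ \cite{P2}. Dessai and Wilking \cite{DW} lowered the
required rank to about $n/4$. As far as we know, no bound growing more slowly
than linearly in $n$ has been obtained.

Our goal is to remove the dependence on $n$.

\begin{theorem}\label{th:main}
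Let $M$ be a cohomology $\CP^n$. If a torus of rank at least four acts smoothly
and effectively on $M$, then $p(M)=(1+x^2)^{n+1}$.
\end{theorem}

We make no assumption on the fixed point set or on the isotropy groups. The
theorem does not reach circle actions, so Petrie's conjecture in its original
form remains open. It does bound the symmetry of any counterexample by an
absolute constant.

\begin{corollary}\label{co:degree}
If the Pontryagin class of a cohomology $\CP^n$ is not standard, then every
compact Lie group acting smoothly and effectively on it has rank at most $3$
and dimension at most $21$. For each $n\geq3$, these bounds hold for all but
finitely many diffeomorphism types of homotopy $\CP^n$.
\end{corollary}

One cannot prove Theorem~\ref{th:main} by showing that the tangent
representations at the fixed points are always those of a linear action. At
least for circles this is false, by Petrie's exotic examples. In the example
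recalled in Section~\ref{sec:example}, however, the discrepancy is the same at
every fixed point. We show that in rank at least four this is always so
(Theorem~\ref{th:constant}), and that it forces the Pontryagin class to be
standard.

Our point of view resembles that of Goldin, Holm and Knutson \cite{GHK}. To a manifold
$Y$ with an action of a torus $T$ they attach the {\dfn inertial cohomology}
$\bigoplus_{g\in T}H_T^*(Y^g)$, which has one {\dfn sector} $Y^g$ for each
element of the torus. They compute it by restricting all the sectors to $Y^T$.
There a sector is described by the {\dfn logweights} of $g$, the numbers
$a\in[0,1)$ for which $e^{2\pi ia}$ is an eigenvalue of $g$ on the tangent
space. We apply this terminology to the difference between $M$ and a linear
action on $\CP^n$. The sectors give two kinds of information.
Their dimensions constrain the discrepancy at each fixed point separately. The
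constancy of the logweights along a connected sector relates the discrepancies
at two fixed points. In our key step, Proposition~\ref{pr:twoplanes}, these
combine to make a certain slope an integer of absolute value at most $2$, and
then to make it vanish.

Several ingredients have a history. The polynomial in
Proposition~\ref{pr:defect} is Petrie's \cite{P1}. Describing a torus action on
a cohomology projective space by a configuration of weights goes back to
W.-Y.~Hsiang \cite{HsWY}, and congruences between fixed points are familiar
from GKM theory \cite{GKM}. The minimal distance argument in
Section~\ref{sec:colors} adapts those used for the Sylvester-Gallai theorem and
its three-dimensional analogue \cite{Mo,BM}. Finally, there is a parallel in
positive curvature. Kennard, Wiemeler and Wilking \cite{KWW} obtained a rank
bound independent of the dimension by finding a place where the isotropy
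representation splits; see also \cite{NW}.

In Section~\ref{sec:sectors} we define the discrepancy and collect what the
sectors say about it. Section~\ref{sec:twoplanes} treats weights lying on two
planes through a line. Section~\ref{sec:colors} is pure incidence geometry, and
supplies enough such planes. We put these together in
Section~\ref{sec:constant}, and pass from the fixed points to the Pontryagin
class in Section~\ref{sec:pontryagin}. Section~\ref{sec:example} works out an
example and explains where the rank hypothesis enters.

\section{The sectors of a cohomology projective space}\label{sec:sectors}

Throughout, $M$ is a cohomology $\CP^n$ with a smooth effective action of a
torus $T$ of rank $r$. Let $\Lambda$ be the weight lattice of $T$ and
$\Lambda_\R=\Lambda\otimes\R$. We write $t^v$ for the character with weight
$v$, so that the representation ring of $T$ is $\Z[\Lambda]$. The
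{\dfn support} of an element of $\Z[\Lambda]$ is the set of weights occurring
in it with nonzero coefficient.

\subsection{The configuration of weights}

Let $\eta$ be the complex line bundle with $c_1(\eta)=x$. Since
$H^1(M;\Z)=0$, the action lifts to $\eta$ \cite{HY}. We fix a lift, and write
$x$ also for the equivariant Chern class. We use the following classical
theorem.

\begin{theorem}[{\cite[Chapter VII]{Br}, \cite{HsWY}}]\label{th:classical}
Let $K\subseteq T$ be a subtorus. Each component of $M^K$ is a cohomology
$\CP^k$ for some $k$, with cohomology generated by the restriction of $x$. The
numbers $k+1$ add up to $n+1$. Over distinct components, $K$ acts on $\eta$ by
distinct characters.
\end{theorem}

In particular, the components of $M^T$ are labeled by their weights on $\eta$.
These form a finite set $A\subset\Lambda$, which we call the
{\dfn configuration}. For $p\in A$, let $M_p$ be the corresponding component,
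let $2n_p$ be its dimension, and put $m_p=n_p+1$. We write
$\pm w_{p,1},\dots,\pm w_{p,n-n_p}$ for the weights of the normal bundle of
$M_p$.

The {\dfn linear model} of $M$ is the projective space of the representation
$\sum_{q\in A}m_qt^{-q}$. It has the same configuration as $M$, and its normal
weights at $p$ are the differences $p-q$, each taken $m_q$ times. Since $M$
need not have an invariant stably almost complex structure, we compare the
complexified tangent bundles.

\begin{definition}
The {\dfn discrepancy} of $M$ is the virtual $T$-bundle
$$\xi:=TM\otimes\C+2-\sum_{q\in A}m_q\big(\eta\,t^{-q}+\eta^{-1}t^{q}\big).$$
Its fiber over a point of $M_p$ is
$$\xi_p=\sum_i\big(t^{w_{p,i}}+t^{-w_{p,i}}\big)
 -\sum_{q\neq p}m_q\big(t^{q-p}+t^{p-q}\big)
 =:\sum_{v\neq0}\mu_p(v)\,t^v .$$
\end{definition}

For an affine subspace $V\subseteq\Lambda_\R$, let $\vec V$ be the parallel
linear subspace, and let $\xi_p^V$ be the part of $\xi_p$ supported in
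$\vec V$. For a primitive $\alpha\in\Lambda$, let $\xi_p^\alpha$ be the part
supported in $\R\alpha$.

\subsection{The defect of a sector}

Let $u\in\Lambda$ be nonzero. The kernel of $t^u$ is the product of a torus and
a cyclic group, so it has a topological generator $g$. Then $M^g$ is the fixed
set of $\ker t^u$. We compare its component through $M_p$ with the
corresponding component in the linear model.

\begin{definition}
The {\dfn defect} of this sector at $p$ is
$$\delta_p(u):=\sum_{q\neq p,\ q-p\in\Z u}m_q\ -\ \#\{i: w_{p,i}\in\Z u\}
 \ =\ -\sum_{d\geq1}\mu_p(du).$$
It is half the dimension of the linear component minus half the dimension of
the actual one.
\end{definition}

A single Laurent polynomial records the defects of all these sectors.

\begin{proposition}\label{pr:defect}
Let $u=N\alpha$, with $\alpha$ primitive and $N\geq1$. Then
$\delta_p(u)\geq0$, with equality if $N$ is $1$ or a prime power.
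\end{proposition}

\begin{proof}
Consider the rational function
$$\psi_p:=\prod_{q\neq p}(1-t^{p-q})^{m_q}\Big/\prod_i(1-t^{w_{p,i}}).$$
We claim that $\psi_p\in\Z[\Lambda]$ and $\psi_p(1)=\pm1$.

Since $M$ is orientable and $H^3(M;\Z)=0$, it has a spin$^c$ structure. The
determinant line bundle is a power of $\eta$, so $T$ acts on it. Hence the
cover of $T$ with weight lattice $\frac12\Lambda$ acts on the spin$^c$
structure. Twist the Dirac operator by
$$\beta=(\eta\,t^{-p}-1)^{n_p}\prod_{q\neq p}(\eta\,t^{-q}-1)^{m_q}.$$
The equivariant Chern character of $\beta$ vanishes on $M_q$ for $q\neq p$. On
$M_p$ it equals a generator of the top cohomology times
$\prod_{q\neq p}(t^{p-q}-1)^{m_q}$. By the fixed point formula \cite{AS}, the
equivariant index is therefore $\pm t^c\psi_p$ for some $c\in\frac12\Lambda$.
The index lies in $\Z[\frac12\Lambda]$, and its value at $t=1$ is
$\int_Mx^n=\pm1$. This proves the claim.

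Let $\Phi_N$ be the $N$th cyclotomic polynomial. As $N\alpha$ runs over the
nonzero weights up to sign, the elements $\Phi_N(t^\alpha)$ are pairwise
nonassociate primes of $\Z[\Lambda]$. Up to a unit,
$$\psi_p=\prod_{\pm N\alpha}\Phi_N(t^\alpha)^{\delta_p(N\alpha)}.$$
So all the exponents are nonnegative. Finally, $\Phi_1(1)=0$, and
$\Phi_N(1)=\ell$ when $N$ is a power of a prime $\ell$. These factors cannot
occur, because $\psi_p(1)=\pm1$.
\end{proof}

\begin{corollary}\label{co:local}
Let $p\in A$, and let $\alpha\in\Lambda$ be primitive.
\begin{enumerate}
\item If $v$ is one of the $w_{p,i}$, or lies in the support of $\xi_p$, then
  $dv=q-p$ for some $q\in A\setminus\{p\}$ and some nonzero integer $d$. In
  particular, $A$ affinely spans $\Lambda_\R$.
\item We have $\sum_{d\geq1}\mu_p(d\alpha)=0$ and
  $\prod_{d\geq1}d^{\,\mu_p(d\alpha)}=1$.
\item If $\xi_p^\alpha\neq0$, and $d$ is the largest integer with
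  $\mu_p(d\alpha)\neq0$, then $p+d\alpha$ or $p-d\alpha$ lies in $A$.
\item Suppose that $A\cap(p+\R\alpha)\subseteq\{p-u,\,p,\,p+u\}$ for some $u$.
  Then every $w_{p,i}$ in $\R\alpha$ equals $\pm u$, and $\xi_p^\alpha=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $v=w_{p,i}$, part (1) follows from $\delta_p(v)\geq0$. Any other weight of
$\xi_p$ is itself a difference $\pm(q-p)$. The $w_{p,i}$ span $\Lambda_\R$
because the action is effective.

In (2), the sum is $-\delta_p(\alpha)=0$. The exponent of a prime $\ell$ in the
product is $-\sum_{k\geq1}\delta_p(\ell^k\alpha)=0$.

In (3) we have $\mu_p(d\alpha)=-\delta_p(d\alpha)$, so this coefficient is
negative. Hence $\pm d\alpha$ is a weight of the linear model at $p$.

In (4), each $w_{p,i}$ in $\R\alpha$ divides $u$, by (1). By (2), there are as
many of them as there are weights of the linear model in this direction, and
their lengths have the same product. The latter weights are all $\pm u$, so the
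former are too.
\end{proof}

\subsection{Logweights along a line}

If $M_p$ and $M_q$ lie in one component of the sector $M^g$, then $g$ has the
same logweights on $\xi_p$ and on $\xi_q$. Equivalently, these two virtual
representations agree on the closed subgroup generated by $g$. Given a subgroup
$H\subseteq\Lambda_\R$, we say that two elements of $\Z[\Lambda]$ are
{\dfn congruent modulo $H$} if they have the same image in $\Z[\Lambda_\R/H]$.

Let $L$ be a line containing at least two points of $A$, with primitive
direction $\alpha$. Let $K_L$ be the subtorus $\ker t^\alpha$. The points of
$A\cap L$ all restrict to the same weight of $K_L$. So by
Theorem~\ref{th:classical}, the $M_p$ with $p\in A\cap L$ lie in a single
component $M_L$ of $M^{K_L}$.

\begin{lemma}\label{le:congruence}
Let $p,q$ be distinct points of $A$, and $L$ the line through them.
\begin{enumerate}
\item $\xi_p$ and $\xi_q$ are congruent modulo $\R(q-p)$.
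\item If $A\cap L=\{p,q\}$, they are congruent modulo $\Z(q-p)$.
\end{enumerate}
The same holds for $\xi_p^V$ and $\xi_q^V$, for any affine subspace
$V\supseteq L$.
\end{lemma}

\begin{proof}
The group $K_L$ acts trivially on the connected manifold $M_L$, which gives
(1). In case (2), Corollary~\ref{co:local}(4) says that the weights of $TM_L$
along $M_p$ are $0$ and $\pm(q-p)$. So the possibly disconnected group
$\ker t^{q-p}$ acts trivially on a tangent space of $M_L$, hence on $M_L$. This
gives (2). The last statement holds because $\vec V$ is a union of cosets of
$\R(q-p)$.
\end{proof}

\section{Two planes through a line}\label{sec:twoplanes}

The congruences of Lemma~\ref{le:congruence} only determine projections of the
$\xi_p$, and different weights may cancel in a projection. In this section we
treat a situation in which such cancellation can be ruled out.

\begin{proposition}\label{pr:twoplanes}
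Let $P_1\neq P_2$ be affine planes in $\Lambda_\R$ meeting in a line $L$, and
let $V$ be the three-dimensional affine space they span. Suppose that
$$A\cap V\subseteq P_1\cup P_2,$$
and that both sets $B_i:=(A\cap P_i)\setminus L$ are nonempty. Then $\xi_p^V$
is the same for all $p\in A\cap V$, and is supported in $\vec L$.
\end{proposition}

\begin{proof}
Let $q\in B_i$. A line in $V$ through $q$ that is not contained in $P_i$ meets
$A$ in at most one further point, which lies on the other plane. By
Corollary~\ref{co:local}(4),
\begin{equation}\label{eq:support}
\xi_q^V\text{ is supported in }\vec P_i\qquad\text{for }q\in B_i .
\end{equation}

Let $\pi$ be an affine function on $V$ with zero set $P_2$, and let $\vec\pi$
be its linear part. Choose $q_1\in B_1$ at which $|\pi|$ is largest. Since
$\pi$ vanishes on $P_2$, this is also its largest value on $A\cap V$. We first
show that $\xi_{q_1}^V$ is supported in $\vec L$.

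Pick any $q_2\in B_2$ and put $u=q_1-q_2$. The line through $q_1$ and $q_2$
contains no third point of $A$, so $\xi_{q_1}^V$ and $\xi_{q_2}^V$ are
congruent modulo $\Z u$. Let $v$ lie in the support of $\xi_{q_1}^V$. Since
$u\notin\vec P_1$, it follows from \eqref{eq:support} that no other element of
this support lies in $v+\Z u$. Hence $v-\theta u$ lies in the support of
$\xi_{q_2}^V$ for some {\em integer} $\theta$. By \eqref{eq:support} again,
$\vec\pi(v-\theta u)=0$, that is,
$$\vec\pi(v)=\theta\,\pi(q_1).$$
On the other hand, Corollary~\ref{co:local}(1) gives $dv=q-q_1$ for some
nonzero integer $d$ and some $q\in A\cap V$. Thus
$$|\vec\pi(v)|\leq|\pi(q)-\pi(q_1)|\leq2\,|\pi(q_1)|,$$
and so $|\theta|\leq2$.

Now let $\alpha\in\vec P_1\setminus\vec L$ be a primitive weight. Then
$\vec\pi(\alpha)\neq0$, so there is a unique $v_0\in\R\alpha$ with
$\vec\pi(v_0)=\pi(q_1)$. We have just shown that
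$$\xi_{q_1}^\alpha=k_1\big(t^{v_0}+t^{-v_0}\big)+k_2\big(t^{2v_0}+t^{-2v_0}\big)$$
for some integers $k_1,k_2$. The two equations of Corollary~\ref{co:local}(2)
give $k_1+k_2=0$ and then $2^{k_2}=1$. Hence $\xi_{q_1}^\alpha=0$. This proves
that $\zeta:=\xi_{q_1}^V$ is supported in $\vec L$.

Next, let $q\in B_2$. Both $\xi_q^V$ and $\zeta$ are supported in $\vec P_2$.
They are congruent modulo $\R(q_1-q)$, and projection along $q_1-q$ is
injective on $\vec P_2$. So $\xi_q^V=\zeta$. The same argument, starting from
$q_2$, shows that $\xi_q^V=\zeta$ for every $q\in B_1$.

Finally, let $p\in A\cap L$ and put $\rho=\xi_p^V-\zeta$. By
Corollary~\ref{co:local}(1), $\rho$ is supported in $\vec P_1\cup\vec P_2$. By
Lemma~\ref{le:congruence}(1), it is congruent to $0$ modulo $\R(q_1-p)$, and
also modulo $\R(q_2-p)$. If $v\in\vec P_2\setminus\vec L$, then the coset
$v+\R(q_1-p)$ misses $\vec P_1$ and meets $\vec P_2$ only in $v$. So $v$ is not
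in the support of $\rho$. Using $q_2$, we exclude $\vec P_1\setminus\vec L$ in
the same way. Thus $\rho$ is supported in $\vec L$, where projection along
$q_1-p$ is injective. Hence $\rho=0$.
\end{proof}

\section{Two-colored point sets}\label{sec:colors}

The {\dfn Sylvester-Gallai theorem} says that if a finite subset of a real
projective space is not contained in a line, then some line contains exactly
two of its points (see e.g.\ \cite{BM}). We also need a version with two
colors.

Let $X\subset\R^3$ be a finite set whose points are colored red or blue. A line
or a plane is {\dfn mixed} if it is affinely spanned by points of $X$ and
contains points of both colors.

\begin{theorem}\label{th:colors}
Suppose that $X$ is not contained in a plane and that both colors occur. Then
at least one of the following exists:
\begin{enumerate}
\item a mixed line containing at most three points of $X$;
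\item a mixed plane $P$ such that $X\cap P$ lies on two lines in $P$ meeting
  at a point of $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a point $o\in\R^3$ lying on no plane spanned by points of $X$. Each such
plane is the zero set of a unique affine function taking the value $1$ at $o$,
which we call its {\dfn equation}. There is a mixed plane, so we can fix
$h\in X$ that is missed by some mixed plane. Among the mixed planes missing
$h$, let $P$ be one whose equation $f$ minimizes $|f(h)|$. We consider two
cases.

Suppose first that some $y\in X\cap P$ lies on three mixed lines
$\ell_1,\ell_2,\ell_3\subset P$. Let $P_i$ be the plane spanned by $\ell_i$ and
$h$, and let $f_i$ be its equation. These three planes are distinct and contain
the line $\overline{yh}$, so their equations are collinear in the space of
affine functions. Number them so that $f_2$ lies strictly between $f_1$ and
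$f_3$. We claim that
$$X\cap P_2\subseteq\ell_2\cup\overline{yh},$$
which gives (2).

If not, take $z\in X\cap P_2$ on neither line. Then $f(z)\neq0$, since
$P\cap P_2=\ell_2$. Also $f_1(z)$ and $f_3(z)$ are nonzero, since $P_1$ and
$P_3$ meet $P_2$ in $\overline{yh}$. They have opposite signs because
$f_2(z)=0$. So for $i=1$ or $i=3$, there is $s\in(0,1)$ such that
$f'=(1-s)f+sf_i$ vanishes at $z$. Now $f'$ vanishes on $\ell_i$, and
$f'(o)=1$. It is therefore the equation of the mixed plane spanned by $\ell_i$
and $z$. But $f'(h)=(1-s)f(h)$, contradicting the choice of $P$.

Suppose instead that each point of $X\cap P$ lies on at most two mixed lines in
$P$. Then
\begin{equation}\label{eq:twoseen}
\text{\parbox{0.8\linewidth}{if $z\in X\cap P$ is not on a line
$\ell\subset P$, then $\ell$ contains at most two points of the color opposite
to that of $z$.}}
\end{equation}
We may assume that (1) fails, so that every mixed line contains at least four
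points of $X$. Choose a mixed line $\ell\subset P$ and a point
$z\in(X\cap P)\setminus\ell$. Exchanging the colors if necessary, we may assume
that $z$ is red. Let $b$ be a blue point of $\ell$, and let $\ell'$ be the
mixed line $\overline{bz}$.

By \eqref{eq:twoseen}, $\ell$ has at most two blue points, hence at least two
red ones. Applying \eqref{eq:twoseen} to a red point of $\ell$, we see that
$\ell'$ also has at least two red points. A second blue point on $\ell$ would
then lie on three mixed lines, namely $\ell$ and the lines to two red points of
$\ell'$. So $b$ is the only blue point of $\ell$, and $\ell$ has at least three
red points. By \eqref{eq:twoseen}, every blue point of $P$ lies on $\ell$.
Every red point of $P$ lies on $\ell\cup\ell'$, as these are the only mixed
lines in $P$ through $b$. So $P$ satisfies (2).
\end{proof}

\section{The representations at the fixed points}\label{sec:constant}

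We now show that the discrepancy does not vary from one fixed point to another.
We begin with fixed points lying on one line.

\begin{lemma}\label{le:lines}
Suppose that $r\geq4$. Let $L$ be a line that meets $A$ and has primitive
direction $\alpha\in\Lambda$. Then $\xi_p^\alpha$ is the same for all
$p\in A\cap L$. It is zero if $A\cap L$ has at most three points.
\end{lemma}

\begin{proof}
The affine planes containing $L$ form a real projective space of dimension
$r-2\geq2$. Those that meet $A\setminus L$ form a finite subset, which spans
this projective space by Corollary~\ref{co:local}(1). By the Sylvester-Gallai
theorem, some projective line contains exactly two of them, say $P_1$ and
$P_2$. These planes satisfy the hypotheses of Proposition~\ref{pr:twoplanes},
and the first statement follows.

If $A\cap L$ has at most two points, then $\xi_p^\alpha=0$ by
Corollary~\ref{co:local}(4). Suppose that it has three, and that the common
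value of $\xi_p^\alpha$ is nonzero. Let $d\alpha$ be its largest weight. By
Corollary~\ref{co:local}(3), each of the three points differs from another one
by $\pm d\alpha$. So they are of the form $p-d\alpha$, $p$, $p+d\alpha$. Then
Corollary~\ref{co:local}(4) gives $\xi_p^\alpha=0$ at the middle point, a
contradiction.
\end{proof}

\begin{theorem}\label{th:constant}
Suppose that $r\geq4$. There is a virtual representation $\zeta\in\Z[\Lambda]$
such that $\xi_p=\zeta$ for every $p\in A$.
\end{theorem}

\begin{proof}
Fix a primitive $\alpha\in\Lambda$. It is enough to show that $\xi_p^\alpha$ is
independent of $p$. Let $A'$ be the image of $A$ in $\Lambda_\R/\R\alpha$. It
affinely spans this space, which has dimension $r-1\geq3$. By
Lemma~\ref{le:lines}, $p\mapsto\xi_p^\alpha$ is a function on $A'$.

Suppose that this function is not constant. Color red the points at which it
takes one chosen value, and color the other points blue. Choose a
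three-dimensional affine subspace that is spanned by points of $A'$ and
contains both colors. We apply Theorem~\ref{th:colors} to the points of $A'$ in
this subspace.

In case (1), the preimage of the mixed line is a plane $\Pi\subset\Lambda_\R$,
and $A\cap\Pi$ lies on at most three lines parallel to $\alpha$. Any line in
$\Pi$ with a different direction contains at most three points of $A$. By
Lemma~\ref{le:lines}, $\xi_p^\Pi=\xi_p^\alpha$ for every $p\in A\cap\Pi$. Let
$p,q\in A\cap\Pi$ lie over points of different colors. Then $\xi_p^\alpha$ and
$\xi_q^\alpha$ are congruent modulo $\R(q-p)$, and projection along $q-p$ is
injective on $\R\alpha$. Hence $\xi_p^\alpha=\xi_q^\alpha$, contrary to the
coloring.

In case (2), let $V$ be the preimage of the mixed plane, and let $P_1,P_2$ be
the preimages of the two lines. They meet in a line $L$ parallel to $\alpha$.
Each contains a point of $A\setminus L$, because the mixed plane is spanned by
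points of $A'$. By Proposition~\ref{pr:twoplanes}, $\xi_p^\alpha$ is constant
on $A\cap V$. This again contradicts the coloring.
\end{proof}

\section{From the fixed points to the Pontryagin class}\label{sec:pontryagin}

Let $\ch_T$ denote the equivariant Chern character, with values in completed
rational equivariant cohomology. By the Leray-Hirsch theorem, $H_T^*(M;\Q)$ is
a free module over $H_T^*(pt;\Q)$ with basis $1,x,\dots,x^n$. The analogous
statement holds for each $M_L$. By the localization theorem, restriction from
$M$ to $M^T$ is therefore injective.

If the fixed points are isolated, Theorem~\ref{th:constant} immediately gives
$\ch_T(\xi)=\ch_T(\zeta)$. In general we must also control the characteristic
classes of $\xi$ along the fixed components.

\begin{proposition}\label{pr:chern}
Suppose that $r\geq3$, and that $\xi_p=\zeta$ for every $p\in A$. Then
$\ch_T(\xi)=\ch_T(\zeta)$.
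\end{proposition}

\begin{proof}
Put $\rho=\xi-\zeta$. Its fiber at every fixed point is the zero virtual
representation. Fix $p\in A$. It is enough to show that $\ch_T(\rho)$ vanishes
on $M_p$.

Let $\alpha_1,\dots,\alpha_e$ be the primitive directions of the vectors $q-p$,
for $q\in A\setminus\{p\}$, listed once up to sign. They span $\Lambda_\R$.
Decompose
$$\rho|_{M_p}=\sum_vt^v\rho_v ,$$
where each $\rho_v$ is an ordinary virtual bundle of rank zero. By
Corollary~\ref{co:local}(1), only weights on the lines $\R\alpha_j$ occur. Put
$y=x-p\in H_T^2(M)$. Its restriction to $M_p$ is the ordinary generator of
$H^*(M_p)$.

Suppose that some $\ch(\rho_v)$ is nonzero. Let $i$ be the lowest degree in
which this happens, so that $1\leq i\leq n_p$. Write $\ch_i(\rho_v)=c_vy^i$,
and form the nonzero Laurent polynomial
$$c=\sum_vc_vt^v\in\Q[\Lambda].$$

We claim that $1-t^{\alpha_j}$ divides $c$ for each $j$. Let $L$ be the line
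$p+\R\alpha_j$, and let $q\neq p$ be another point of $A\cap L$. On $M_L$ we
can decompose $\rho$ into isotypic parts $\rho^\chi$ for the characters $\chi$
of $K_L$. The degree $i$ part of $\ch_T(\rho^\chi)$ is represented by a
homogeneous polynomial $Q$ of degree $i$ in $y$ and the elements of $\Lambda$.
By the choice of $i$, its restriction to $M_p$ is
$$c^\chi y^i,\qquad\text{where } c^\chi=\sum_{v|_{K_L}=\chi}c_v .$$
Since $i\leq n_p$, there are no relations in this degree on $M_p$, and so
$Q=c^\chi y^i$ as a polynomial. At a point of $M_q$, the class $y$ restricts to
$q-p\neq0$, while the fiber of $\rho^\chi$ is zero. Hence $c^\chi=0$ for every
$\chi$. This says that $c$ vanishes on $K_L$, which proves the claim.

The elements $1-t^{\alpha_j}$ are pairwise nonassociate primes, so their
product divides $c$. The Newton polytope of $c$ thus has the zonotope
$\sum_j[0,\alpha_j]$ as a Minkowski summand, and has at least as many vertices
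as this zonotope. The vertices of the zonotope correspond to the chambers of
the arrangement of hyperplanes $\alpha_j^\perp$. Three independent hyperplanes
cut out $8$ chambers, and each further hyperplane adds at least $2$. So the
Newton polytope of $c$ has at least $2e+2$ vertices.

On the other hand, the support of $c$ lies on $e$ lines, and a line contains at
most two vertices of a polytope. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:constant} and Proposition~\ref{pr:chern}, $\ch_T(\xi)$ is
pulled back from a point. Forget the action. Since $\xi$ has rank zero, we get
$\ch(\xi)=0$, that is,
$$\ch(TM\otimes\C)=(n+1)(e^x+e^{-x})-2 .$$
Hence $p(M)=(1+x^2)^{n+1}$ in rational cohomology. As $H^*(M;\Z)$ is
torsion-free, the equality holds over $\Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:degree}]
The bound on the rank is Theorem~\ref{th:main} applied to a maximal torus.
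Among compact Lie groups of rank at most $3$, the largest dimension is $21$,
attained in types $B_3$ and $C_3$. For the last statement, recall that in
dimension at least five, the homotopy type and the Pontryagin classes determine
a closed simply connected manifold up to finitely many diffeomorphism types
\cite{Su}.
\end{proof}

\section{An exotic action, and tori of small rank}\label{sec:example}

\subsection{Petrie's action on $\CP^3$}

To illustrate the discrepancy and the defect, we compute them for an exotic
circle action from \cite{P1}. Here $\Lambda=\Z$, the fixed points are isolated,
and $A=\{0,1,6,7\}$. Up to sign, the weights are as follows.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c||c|c|c|c|}
p & 0 & 1 & 6 & 7\\ \hline\hline
\text{linear model} & 1,6,7 & 1,6,5 & 1,6,5 & 1,6,7\\ \hline
M & 2,3,7 & 2,3,5 & 2,3,5 & 2,3,7\\ \hline
\end{array}
$$
At every fixed point, the weights $1,6$ have been traded for $2,3$. So the
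discrepancy is constant, equal to
$$\zeta=(t^2+t^{-2})+(t^3+t^{-3})-(t+t^{-1})-(t^6+t^{-6}).$$
Half the dimensions of the sectors through the fixed point $p=0$ are these.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c||c|c|c|c|c|}
\text{order of }g & 1 & 2 & 3 & 6 & 7\\ \hline\hline
\text{linear model} & 3 & 1 & 1 & 1 & 1\\ \hline
M & 3 & 1 & 1 & 0 & 1\\ \hline
\text{defect} & 0 & 0 & 0 & 1 & 0\\ \hline
\end{array}
$$
The only defect occurs at order $6$, as Proposition~\ref{pr:defect} permits,
and $\psi_p=\Phi_6(t)$ up to a unit. Note that $\zeta$ involves four different
multiples of one weight. In the proof of Proposition~\ref{pr:twoplanes} there
was room for only two. Note also that $A$ has four points on a line, the fewest
that the argument of Lemma~\ref{le:lines} allows for a nonzero constant
discrepancy.

\subsection{Where the rank is used}

The hypothesis $r\geq4$ enters twice. In Lemma~\ref{le:lines}, the projection
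of $A$ from a line must not be collinear. In Theorem~\ref{th:constant}, the
projection of $A$ along a direction must not be coplanar. The remaining
arguments need only $r\geq3$.

For $r=3$, the planes through a line form a single pencil, and the
Sylvester-Gallai theorem gives no information. For $r=1$, all the weights lie
on one line, so there are no transverse congruences at all. We do not know
whether the discrepancy must be constant in these cases, or when $r=2$.

\end{document}
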